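\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mD}{\mathcal{D}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[One-sided surfaces and systolic freedom]{One-sided surfaces and systolic freedom in hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define Hempel distance for splittings of a 3-manifold into a book of $I$-bundles and a collection of handlebodies, and show that a distance bound depending only on the genera of the handlebodies determines the $\Z_2$-Thurston norm. We use this to construct closed hyperbolic 3-manifolds, with injectivity radius bounded below and volume $V \to \infty$, in which every loop that is non-trivial mod 2 has length at least $c \log V$ and every surface that is non-trivial mod 2 has area at least $cV$. Thus hyperbolic 3-manifolds are systolically free mod 2. The logarithmic rate of freedom is the largest possible.
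\end{abstract}

\maketitle

Let $M$ be a closed, connected, orientable Riemannian 3-manifold. All homology and cohomology groups will have coefficients in $\Z_2$. When $H_1(M) \neq 0$, the \textit{systole} $\sys_1(M)$ is the least length of a loop that is non-zero in $H_1(M)$, and $\sys_2(M)$ is the least area of a cycle that is non-zero in $H_2(M)$. In particular, one-sided surfaces count towards $\sys_2$. A family of manifolds is \textit{systolically free} if the ratio
$$\frac{\sys_1(M) \, \sys_2(M)}{\vol(M)}$$
is unbounded on it.

Gromov~\cite{gromov} expected that there would be no such family with mod 2 coefficients. Freedman~\cite{freedman} found the first one, and raised the problem of how fast the ratio can grow with the volume once the curvature is normalized. The examples of Freedman-Meyer-Luo~\cite{fml} give growth of order $\sqrt{\log \vol}$. Power law growth occurs for systoles of intermediate dimension in higher dimensional manifolds~\cite{fh}, but Alpert-Balitskiy-Guth~\cite{abg} showed that in our setting, under bounded local geometry, the ratio grows more slowly than any power of the volume. As far as we know, $\sqrt{\log \vol}$ has remained the best lower bound for 3-manifolds, and it has not been known whether hyperbolic 3-manifolds are systolically free at all. We will determine the growth rate and show that it is attained in constant curvature:

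\begin{Thm}
\label{mainthm}
There is a constant $c > 0$ and a sequence of closed, orientable hyperbolic 3-manifolds $M$ with $H_1(M) \neq 0$ and $\vol(M) \to \infty$, each of which has injectivity radius at least $c$ and satisfies
$$\sys_1(M) \geq c \log \vol(M), \qquad \sys_2(M) \geq c \vol(M).$$
\end{Thm}

\begin{Thm}
\label{upperthm}
There is a constant $C$ such that every closed, orientable hyperbolic 3-manifold with $H_1(M) \neq 0$ satisfies
$$\sys_1(M) \, \sys_2(M) \leq C \vol(M) \log (1 + \vol(M)).$$
The same holds for Riemannian 3-manifolds with sectional curvatures in $[-1,1]$ and injectivity radius at least $\iota$, with $C$ depending on $\iota$.
\end{Thm}

Theorem~\ref{upperthm} is a routine application of the region growing method of~\cite{lr} and~\cite{gvy}, and is included to show that Theorem~\ref{mainthm} is sharp. The usual lower bound for $\sys_2$ in a hyperbolic manifold comes from the injectivity radius, as in~\cite{gl}, and in dimension three it is at best of order $\sqrt{\vol}$. On the other hand, there are 2-complexes of bounded valence with the combinatorial analogues of the bounds in Theorem~\ref{mainthm}; see Kaufman-Kazhdan-Lubotzky~\cite{kkl} and Evra-Kaufman-Z\'emor~\cite{ekz}. The problem is to pass from such a complex to a hyperbolic 3-manifold without creating any smaller cycles.

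For this we will use an idea of Johnson~\cite{johnson}. He considered a twisted interval bundle glued to a handlebody, and measured the distance in the curve complex from the boundaries of vertical annuli to the boundaries of disks. Extending a result of Hartshorn~\cite{hartshorn}, he showed that when this distance is large, there are no unexpected one-sided or incompressible surfaces of small genus. We will replace the interval bundle by a book of $I$-bundles~\cite{cs}.

By a \textit{book} in $M$, we mean a 2-complex made up of a link, whose components are the \textit{bindings}, and compact, connected, orientable surfaces with non-empty boundary and negative Euler characteristic, called the \textit{pages}. The interiors of the pages are disjointly embedded in the complement of the link. Each boundary circle of a page maps homeomorphically to a binding, and each binding receives at least three circles. A book is a \textit{book splitting} if cutting $M$ along it produces handlebodies $H_v$. The \textit{distance} $d_v$ is the distance in the curve complex of $\partial H_v$ from the loops that map to bindings to the loops that bound disks in $H_v$. The splitting is \textit{full} if every class in $H_2(M)$ is represented by a union of pages.

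The \textit{$\Z_2$-Thurston norm} $\|\beta\|$ of a class $\beta \in H_2(M)$ is the minimum of $\chi_-(T)$ over embedded, possibly one-sided surfaces $T$ representing $\beta$, where $\chi_-(T)$ is the sum of $\max\{0,-\chi\}$ over the components of $T$~\cite{jrt}.

\begin{Thm}
\label{distthm}
If $M$ has a book splitting with $d_v \geq 8$ for all $v$ then $M$ is irreducible and atoroidal. If the splitting is full and $d_v \geq 7 + 6|\chi(\partial H_v)|$ for all $v$ then $\|\beta\|$ is the minimum of $\sum |\chi(P)|$ over all unions of pages $P$ that represent $\beta$.
\end{Thm}

In~\cite{hartshorn} and~\cite{johnson}, the distance has to be large compared to the genus of the surface being ruled out. Here it only has to be large compared to the genus of a single handlebody. This will let us control surfaces of unbounded genus using finitely many gluing maps, and hence with volume proportional to the number of pages.

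The $\Z_2$-Thurston norm has been computed for some special families, most recently Sol manifolds~\cite{dw}. Burton-de Mesmay-Wagner~\cite{bdw} used thickened 2-complexes to show that finding one-sided surfaces of given genus is NP-hard. Because Theorem~\ref{distthm} is an exact formula, it also lets us prescribe the norm up to scale:

\begin{Thm}
\label{normthm}
Let $r \geq 3$ and let $y : \Z_2^r \to \mathbb{Q}$ vanish at zero, be positive elsewhere and satisfy $y(\alpha + \beta) \leq y(\alpha) + y(\beta)$. Then there is an integer $k > 0$, a closed hyperbolic 3-manifold $M$ and an isomorphism $H_2(M) \cong \Z_2^r$ that takes the $\Z_2$-Thurston norm to $ky$.
\end{Thm}

We proceed as follows: Section~\ref{distsect} constructs full book splittings of high distance. Section~\ref{handlesect} contains a Lemma about surfaces in handlebodies, which is used to prove Theorem~\ref{distthm} in Section~\ref{boundsect}. The 2-complexes that we need are described in Section~\ref{congsect}. The geometry of the resulting manifolds is studied in Section~\ref{blocksect}, and Theorem~\ref{mainthm} is proved in Section~\ref{syssect}. Theorems~\ref{upperthm} and~\ref{normthm} are proved in Sections~\ref{uppersect} and~\ref{normsect}.

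\section{Distance}
\label{distsect}

Let $B \subset M$ be a book splitting, $L$ its link of bindings and $N$ a closed regular neighborhood of $B$. Since $N \setminus B$ is a collar, we can identify the handlebodies $H_v$ with the closures of the components of $M \setminus N$. The surface $\Sigma_v = \partial H_v$ is a union of copies of pages, glued along a collection $\gamma_v$ of loops that map homeomorphically to bindings. Because the pages have negative Euler characteristic, these loops are essential and $\Sigma_v$ has genus at least two. If $\mD_v$ is the set of essential loops that bound disks in $H_v$ then $d_v = d(\gamma_v, \mD_v)$.

The \textit{dual complex} $X$ has a vertex $v$ for each handlebody, an edge $e$ for each page $P_e$ and a polygon for each binding, attached along the edge path traced out by a meridian of the binding.

Conversely, we will say that a finite, connected 2-complex $X$ is \textit{admissible} if its 2-cells are polygons with at least three sides, every edge lies in a polygon and every vertex link is connected. For each edge $e$, choose a page $P_e$ with one boundary circle for each side of a polygon that maps to $e$. Take a copy of $e \times P_e$ for each edge and a solid torus $D \times S^1$ for each polygon $D$. For each side $s$ of $D$ that maps to $e$, glue $s \times S^1$ to the product of $e$ and the corresponding circle of $\partial P_e$. Choose the direction of the map between the circles so that the resulting manifold $N$ is oriented. Because the links are connected, $N$ has one boundary component $\Sigma_v$ for each vertex. Filling these with handlebodies produces a book splitting with dual complex $X$.

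There is a projection $N \to X$ that sends $\Sigma_v$ to $v$. Thus a finite cover $X'$ of $X$ determines a cover $N'$ of $N$ in which each boundary component is a copy of some $\Sigma_v$.

A sum of pages $\sum w(e) P_e$ is a cycle exactly when $w$ is a 1-cocycle on $X$, so $H_2(N)$ is the group of 1-cocycles. The class of $\Sigma_v$ is the coboundary of the vertex $v$. The Mayer-Vietoris sequence therefore gives an injection $H^1(X) \to H_2(M)$. It is onto, i.e.\ the splitting is full, if and only if the kernels of the two maps
$$H_1(\partial N) \to H_1(N), \qquad H_1(\partial N) \to \textstyle\bigoplus_v H_1(H_v)$$
intersect trivially. In this case we will identify $H^1(X)$ with $H_2(M)$. Write $|w|$ for the sum of $|\chi(P_e)|$ over the edges with $w(e) = 1$, and let $\|\beta\|_X$ be the minimum of $|w|$ over the cocycles representing $\beta$.

\begin{Lem}
\label{filllem}
Let $N$ be built from an admissible complex $X$ and let $d > 0$. For each vertex $v$, there is a finite list of handlebody fillings of $\Sigma_v$, all of distance at least $d$, with the following property: For every connected finite cover $X'$ of $X$, we can fill each component of $\partial N'$ with a handlebody from the corresponding list so that the resulting splitting is full.
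\end{Lem}

\begin{proof}
Choose loops $a_1, b_1, \dots, a_g, b_g$ in $\Sigma_v$ such that $a_i$ meets $b_i$ once and all other pairs are disjoint. For each of the $2^g$ ways to select one loop from every pair, take the handlebody in which the selected loops bound disks, and let $\mD$ be its disk set.

By~\cite[Theorem 2.7]{hempel}, there are loops arbitrarily far from $\mD$. The group of mapping classes that act trivially on $H_1(\Sigma_v)$ has finite index, so it has finitely many orbits of vertices in the curve complex. Hence every loop is within a uniform distance of the orbit of $\gamma_v$, and this group contains an element $\phi$ with $d(\phi(\gamma_v), \mD) \geq d$. Change the gluing by $\phi^{-1}$ and put the resulting handlebody on the list. The kernel of the map from $H_1(\Sigma_v)$ to its homology is still spanned by the selected loops.

Given $X'$, the lifts of all these loops form a symplectic basis $\{a_i, b_i\}$ for $H_1(\partial N')$. The kernel $W$ of the map to $H_1(N')$ is isotropic. We need to select one element from each pair so that the selected elements span a subspace meeting $W$ trivially. This is a well known fact from symplectic linear algebra~\cite{arnold}: Let $I$ be a maximal set of indices such that $A = \langle a_i : i \in I \rangle$ meets $W$ trivially. Then $A + W$ contains every $a_j$. Suppose $z \in W$ lies in $A \oplus \langle b_j : j \notin I \rangle$. Then $z$ is orthogonal to both $A$ and $W$, and hence to every $a_j$. Thus its $b_j$ coordinates vanish and $z \in A \cap W = 0$.
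\end{proof}

Note that the fillings are chosen vertex by vertex, so the closed manifold associated to $X'$ need not cover any manifold associated to $X$.

\section{Surfaces in handlebodies}
\label{handlesect}

From here on, surfaces may be one-sided and \textit{incompressible} will mean geometrically incompressible: The boundary of every embedded disk that meets the surface exactly in its boundary also bounds a disk in the surface. For two-sided surfaces, the following Lemma is a standard part of arguments such as Hartshorn's~\cite{hartshorn}.

\begin{Lem}
\label{handlelem}
Let $H$ be a handlebody of genus at least two with disk set $\mD$. Let $Q \subset H$ be a connected, properly embedded, incompressible surface with non-empty boundary that is not boundary parallel. Then every loop $\ell \subset \partial Q$ is essential in $\partial H$ and $d(\ell, \mD) \leq 2(1 - \chi(Q))$.
\end{Lem}

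\begin{proof}
If some loop of $\partial Q$ were trivial in $\partial H$ then, by considering an innermost one, we would find that $Q$ is a boundary parallel disk. Thus the loops are essential. We will induct on $1 - \chi(Q)$. If $Q$ is a disk then $\ell \in \mD$, so assume that it is not.

Choose a collection of disks that cuts $H$ into balls and meets $Q$ in as few components as possible. By incompressibility, there are no loops of intersection. No arc of intersection cuts a disk from $Q$, since surgery along an outermost such disk would give a collection with fewer intersections. The intersection is non-empty because a properly embedded surface in a ball is two-sided, and is a disk if it is incompressible. Thus an outermost arc in one of the disks defines a boundary compression along an essential arc of $Q$. The resulting surface $Q'$ is incompressible. It is either connected or has two components, neither of which is a disk. In both cases, each component has Euler characteristic greater than $\chi(Q)$.

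Assume for contradiction that every component $Q_i$ of $Q'$ is parallel to a subsurface $F_i \subset \partial H$, through a product region $R_i$. We recover $Q$ by attaching a band along an arc $\delta \subset \partial H$ that meets every $Q_i$ and has interior disjoint from $Q'$. If $\delta$ lies outside every $F_i$ then the $F_i$ are disjoint and $Q$ is parallel to their union with a neighborhood of $\delta$, contrary to assumption. Otherwise we can assume $\delta \subset F_1$, so that $Q$ lies in a slight enlargement of $R_1$. It separates this region, since $H_2(R_1, F_1) = 0$, so it is two-sided. The group $\pi_1(Q_1)$ is a proper free factor of $\pi_1(Q)$ that already maps onto $\pi_1(R_1)$. Thus $\pi_1(Q) \to \pi_1(R_1)$ is not injective and $Q$ is compressible by the Loop Theorem, again a contradiction.

So some component $Q_i$ is not boundary parallel. Each loop of $\partial Q_i$ can be isotoped to meet $\ell$ at most once, and so has distance at most two from $\ell$. The bound for $Q$ now follows from the bound for $Q_i$.
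\end{proof}

\section{A local distance bound}
\label{boundsect}

Let $B$ be a book splitting of $M$ and let $T$ be a closed, connected surface transverse to $B$. Cutting $T$ along $B$ produces connected surfaces $Q$ properly embedded in the handlebodies, which we will call \textit{pieces}. A \textit{corner} of a piece $Q \subset H_v$ is a point of $\partial Q \cap \gamma_v$. Let $p(Q)$ be the number of corners and define
$$\kappa(Q) = -\chi(Q) + \tfrac{1}{6} p(Q).$$

The set $T \cap B$ consists of loops and a graph whose vertices are the points of $T \cap L$. A vertex of valence $r \geq 3$ accounts for $r$ corners and contributes $1 - r/2 \leq -r/6$ to $\chi(T \cap B)$. Since $\chi(T) = \chi(T \cap B) + \sum \chi(Q)$, we have
\begin{equation}
\label{eulereq}
-\chi(T) \geq \sum_Q \kappa(Q).
\end{equation}

\begin{Lem}
\label{positionlem}
Assume either that $T$ is a sphere that does not bound a ball, or that $M$ is irreducible and $T$ is an incompressible surface other than a sphere. After replacing $T$ by another such sphere in the first case, or isotoping $T$ in the second, the following hold:
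\begin{enumerate}
\item $T$ meets $B$, and no loop of $T \cap B$ bounds a disk in a page.
\item A boundary parallel piece has no corners and is not a disk.
\item Every other piece $Q \subset H_v$ has $\kappa(Q) \geq (d_v - 7)/6$.
\end{enumerate}
\end{Lem}

\begin{proof}
Among the allowed surfaces, choose $T$ to minimize first $|T \cap L|$ and then the number of components of $T \cap B$. A closed surface in a handlebody is two-sided, so it is either compressible or a sphere bounding a ball. Thus $T$ meets $B$.

Suppose $D$ is either an innermost disk in a page bounded by a loop of $T \cap B$, or a compressing disk for the union of the pieces in some $H_v$. Then $\partial D$ bounds a disk in $T$. Replace that disk by $D$, and in the first situation push $D$ off the page. If $T$ is a sphere then one of the two ways to do this gives a sphere that does not bound a ball. Otherwise, the result is isotopic to $T$ by irreducibility. This removes a component of $T \cap B$ without adding points to $T \cap L$, contradicting minimality. We conclude that (1) holds and that every piece is incompressible.

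Suppose a piece $Q \subset H_v$ is parallel to $F \subset \Sigma_v$ and has a corner. An arc of $\gamma_v \cap F$ and the parallel arc in $Q$ bound a disk in the product region. By incompressibility, we can assume that the other pieces meet this disk only in arcs, whose endpoints are in $\gamma_v$. An outermost subdisk has interior disjoint from $T \cup B$ and is bounded by an arc of $T$ and an arc of $L$. Isotoping $T$ across it removes two points of $T \cap L$, which is a contradiction. So $Q$ has no corners. If $F$ were a disk, it could not contain a loop of $\gamma_v$, so it would lie in a page, contrary to (1). This proves (2).

Finally, let $Q \subset H_v$ be a piece that is not boundary parallel and let $\ell$ be a loop of $\partial Q$. The distance between two essential loops is at most one more than their intersection number~\cite{bowditch}, so $d(\ell, \gamma_v) \leq p(Q) + 1$. By Lemma~\ref{handlelem} and the fact that $\chi(Q) \leq 1$,
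$$d_v \leq p(Q) + 3 - 2\chi(Q) \leq p(Q) + 7 - 6\chi(Q) = 7 + 6\kappa(Q). \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{distthm}]
Assume every $d_v \geq 8$. For a surface $T$ as in Lemma~\ref{positionlem}, every piece has $\kappa(Q) \geq 0$, with equality only for boundary parallel annuli. By (\ref{eulereq}), $T$ cannot be a sphere, so $M$ is irreducible.

If $T$ is an incompressible torus then every piece is a boundary parallel annulus without corners. Pushing the pieces to the boundary homotopes $T$ into the union of $L$ and the closures of the annulus components of $B \setminus (L \cup T)$. Because no page is an annulus, each component of this union is homotopy equivalent to a circle. Thus $\pi_1(T)$ has cyclic image in $\pi_1(M)$, which is impossible. So $M$ is atoroidal.

Now assume that the splitting is full and $d_v \geq 7 + 6|\chi(\Sigma_v)|$ for all $v$. We must show $\|\beta\| = \|\beta\|_X$. If $w$ is a cocycle representing $\beta$ then an even number of boundary circles of the pages with $w(e) = 1$ arrive at each binding. Joining them in pairs by disjoint annuli gives an embedded surface with $\chi_- = |w|$. Thus $\|\beta\| \leq \|\beta\|_X$.

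For the reverse inequality, note that compressions do not increase $\chi_-$, spheres in $M$ are null-homologous and $\|\cdot\|_X$ satisfies the triangle inequality. It therefore suffices to show that $-\chi(T) \geq \|\beta\|_X$ when $T$ is a connected, incompressible surface, other than a sphere, that represents $\beta$. Position $T$ as in Lemma~\ref{positionlem}.

We will say that a vertex $v$ is \textit{good} if every piece in $H_v$ is boundary parallel, and \textit{bad} otherwise. For each piece $Q$ at a good vertex, choose a product region $R_Q$ between $Q$ and a subsurface $F_Q \subset \Sigma_v$. Let $G$ be the subgraph of $X$ spanned by the good vertices.

If $e$ is an edge of $G$ then $T \cap P_e$ consists of loops, since the adjacent pieces have no corners. A point $x \in P_e \setminus T$ has two copies in the boundaries of the handlebodies, one for each side of the page. Add up the number of subsurfaces $F_Q$ containing the first copy and the number containing the second, and let $w(e)$ be the parity of the total. Each of the two numbers changes by one when $x$ crosses a loop of $T \cap P_e$, so $w(e)$ does not depend on $x$.

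We claim that $w$ represents the restriction of $\beta \in H^1(X)$ to $G$. Map $G$ into $M$ by sending each vertex $v$ to a point $x_v$ in the interior of $H_v$, off $T$, and each edge $e$ to an arc that crosses $B$ once, at a point of $P_e \setminus T$. Since $T$ is homologous to a union of pages representing $\beta$, the value of $\beta$ on a cycle in $G$ is the intersection number of the image of the cycle with $T$. Let $u(v)$ be the number of regions $R_Q$ that contain $x_v$. Each piece $Q$ separates $R_Q$ from the rest of its handlebody, so the arc for an edge $e$ from $v$ to $v'$ meets $T$ in $w(e) + u(v) + u(v')$ points mod 2. This proves the claim.

Thus $w$ extends to a cocycle on $X$ that represents $\beta$. Every edge outside $G$ has a bad endpoint, and $|\chi(\Sigma_v)|$ is the sum of $|\chi(P_e)|$ over the ends of edges at $v$. So
$$\|\beta\|_X \leq \sum_{e \subset G,\ w(e) = 1} |\chi(P_e)| + \sum_{v \text{ bad}} |\chi(\Sigma_v)|.$$
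Each $F_Q$ is a union of copies of regions obtained by cutting pages along $T$, and none of these regions is a disk. If $e \subset G$ and $w(e) = 1$ then every region of $P_e$ appears in at least one $F_Q$. Since $\kappa(Q) = -\chi(F_Q)$, the first sum is at most the total of $\kappa(Q)$ over the pieces at good vertices. By Lemma~\ref{positionlem}, each bad vertex $v$ has a piece with $\kappa(Q) \geq |\chi(\Sigma_v)|$, and the remaining pieces have $\kappa(Q) \geq 0$. Hence $\|\beta\|_X \leq -\chi(T)$ by (\ref{eulereq}).
\end{proof}

\section{Congruence complexes}
\label{congsect}

Let $Y$ be the 2-skeleton of a triangulated, closed 4-manifold with fundamental group $\Gamma = SL_3(\Z)$. For each vertex $v$ of $Y$, choose an edge at $v$ and subdivide it by a new vertex $v'$ close to $v$. We will call the edge from $v$ to $v'$ a \textit{short edge}. The resulting complex $X_1$ is admissible, and collapsing its short edges recovers $Y$.

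For each even integer $m > 0$, let $\Gamma(m)$ be the kernel of $\Gamma \to SL_3(\Z/m)$. Let $X_m$ be the corresponding cover of $X_1$ and let $n$ be its degree, so $m \leq n \leq m^9$. In this section and the next two, $c$ and $C$ will denote positive constants that do not depend on $m$ but may change from line to line, and \textit{bounded} will mean bounded independently of $m$.

The following Lemma is standard. The relation between small cocycles and poorly expanding covers is exploited by Lackenby~\cite{lackenby}, and the complexes in~\cite{kkl} and~\cite{ekz} have similar properties.

\begin{Lem}
\label{conglem}
For all large even $m$, the group $H^1(X_m)$ is non-zero, every homotopically non-trivial edge loop in $X_m$ has at least $c \log n$ edges, and every 1-cocycle that is not a coboundary is non-zero on at least $cn$ edges.
\end{Lem}

\begin{proof}
Because $m$ is even, the map that sends a matrix $A$ to the parity of $A_{12}/m$ is a non-trivial homomorphism $\Gamma(m) \to \Z_2$. Thus $H^1(X_m) \neq 0$.

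Collapsing a maximal tree in $X_1$ determines a finite symmetric generating set for $\Gamma$. A non-trivial loop with $k$ edges in $X_m$ gives a product of at most $k$ generators that is a non-trivial element of $\Gamma(m)$. Such a matrix has an entry of absolute value at least $m - 1$, while the entries of the product are at most $C^k$ in absolute value. So $k \geq c \log n$.

The group $\Gamma$ has Kazhdan's property (T), so the Schreier graphs of its finite index subgroups are uniform expanders~\cite{lubotzky}. The 1-skeleton of a connected finite cover of $X_1$ becomes such a graph when we collapse the lifts of the fixed maximal tree. Hence in each of these 1-skeleta, any set $A$ of at most half the vertices is joined to its complement by at least $c|A|$ edges.

A cocycle $w$ that is not a coboundary defines a connected double cover of $X_m$ with vertices $(v,0)$ and $(v,1)$, in which the lifts of an edge $e$ change the second coordinate by $w(e)$. Let $A$ be the set of vertices $(v,0)$. The edges leaving $A$ are the lifts of the edges with $w(e) = 1$, and $|A| \geq n$. The last statement follows.
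\end{proof}

Give every edge of $X_1$ a page of genus one, and apply Lemma~\ref{filllem} with $d$ the maximum of $7 + 6|\chi(\Sigma_v)|$. For each $m$, we get a closed manifold $M = M_m$ with a full book splitting dual to $X = X_m$. By Theorem~\ref{distthm} and Lemma~\ref{conglem}, $M$ is irreducible and atoroidal, $H_2(M) \neq 0$ and
\begin{equation}
\label{genuseq}
\|\beta\| \geq cn \quad \text{for every non-zero } \beta \in H_2(M).
\end{equation}

\section{Blocks}
\label{blocksect}

Every vertex of $X$ lies on exactly one lift of a short edge. For each such lift $e$, with endpoints $v$ and $v'$, define the \textit{block} $K$ to be the union of $H_v$ and $H_{v'}$ along $P_e$. The remaining pages form a book $B'$, with three pages at each binding, that cuts $M$ into the blocks. Its dual complex is a cover of the simplicial complex $Y$. Thus each block is embedded in $M$ and has connected boundary, and if a point lies in two blocks then it lies in a page common to both.

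\begin{Lem}
\label{blocklem}
Each block $K$ is irreducible and atoroidal, has incompressible boundary and contains no essential annulus. The groups $\pi_1(K)$ inject into $\pi_1(M)$, and the images for different blocks are not conjugate. The manifold $M$ is hyperbolic.
\end{Lem}

\begin{proof}
The double of $K$ along its boundary has a book splitting whose bindings are the circles of $\partial P_e$. The pages are the two copies of $P_e$ and the components of $\partial K$ cut along $\partial P_e$, so there are four at each binding. The handlebodies are two copies each of $H_v$ and $H_{v'}$. The loops that map to bindings are among the loops of $\gamma_v$ and $\gamma_{v'}$, so all the distances are at least $8$. By Theorem~\ref{distthm}, the double is irreducible and atoroidal. A compressing disk for $\partial K$ or an essential annulus would double to an essential sphere or torus. This implies the first statement.

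A regular neighborhood of $B'$ also has incompressible boundary. Indeed, its fundamental group is that of a graph of groups with a vertex for each page and each binding. A reduced loop in a boundary component remains reduced in this graph of groups, because it always enters and leaves a binding along different boundary circles of pages.

Thus, after shrinking the blocks slightly, their boundaries are disjoint incompressible surfaces in $M$, and each $\pi_1(K)$ injects. Consider the action of $\pi_1(M)$ on the Bass-Serre tree dual to these surfaces. The subgroup $\pi_1(\partial K)$ of $\pi_1(K)$ is proper, since $H_1(\partial K) \to H_1(K)$ has a kernel. So $\pi_1(K)$ fixes a unique vertex of the tree. Different blocks give vertices in different orbits, so their groups are not conjugate.

Finally, $M$ is Haken and atoroidal. It is not Seifert fibered, since then $\partial K$ would be horizontal and $K$ would be an interval bundle. Thus $M$ is hyperbolic by Thurston's Hyperbolization Theorem~\cite{thurston:bull}.
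\end{proof}

Triangulate the book dual to $X_1$ so that the bindings are subcomplexes, and extend the induced triangulation of each $\Sigma_v$ over each handlebody on its list. This determines a triangulation of $M$ with at most $Cn$ tetrahedra, in which the pages and blocks are subcomplexes. Straightening the tetrahedra shows that
\begin{equation}
\label{voleq}
\vol(M) \leq Cn.
\end{equation}
As $m$ varies, only finitely many isomorphism types of triangulated block, with its boundary divided into pages, appear.

To get further control of the metric, we will use Thurston's Compactness Theorem~\cite{thurston:acyl}: If $K$ has the properties in the first statement of Lemma~\ref{blocklem} then every sequence of discrete, faithful representations $\pi_1(K) \to \mathrm{Isom}^+(\HH^3)$ has a subsequence that converges, after conjugation, to a discrete, faithful representation. (Uniform geometry for manifolds glued from finitely many types of pieces along closed surfaces is developed in~\cite{bmns}. Our blocks meet along subsurfaces, but we need much less than a bilipschitz model.)

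\begin{Lem}
\label{maplem}
There is a map $f : M \to M$, homotopic to the identity, with the following property: If $K$ is a block and $x \in \HH^3$ projects to a point of $f(K)$ then some conjugate of $\pi_1(K)$ is generated by elements that move $x$ a bounded distance.
\end{Lem}

\begin{proof}
Fix a type of block $K$ and a point $o \in \HH^3$. By Thurston's Theorem, there is a compact set $\mathcal{R}$ of discrete, faithful representations of $\pi_1(K)$ that meets the conjugacy class of every such representation. For $\rho \in \mathcal{R}$, define a $\rho$-equivariant map from the vertices of the universal cover of $K$ to $\HH^3$ by sending a fixed representative of each orbit to $o$. By compactness, the endpoints of each edge are sent to points at most some distance $\lambda$ apart. Choose one $\lambda$ for all types of block, and call a map on a set of vertices \textit{short} if it satisfies this bound.

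Let $P$ be a page in $\partial K$ and $\tilde P$ a lift of $P$ to the universal cover of $K$. We claim that there is a constant $\delta$ such that any two short maps on the vertices of $\tilde P$, both equivariant under the restriction of $\rho$ to its stabilizer, differ by at most $\delta$ at every vertex. By equivariance, it is enough to check this for finitely many choices of $\tilde P$ and a vertex $u \in \tilde P$.

The stabilizer of $\tilde P$ contains elements $a$ and $b$ that generate a free group of rank two. A short equivariant map sends $u$ to a point that is moved a bounded distance by $\rho(a)$ and $\rho(b)$. If such points could be arbitrarily far from $o$ then, passing to a limit, we would find $\rho \in \mathcal{R}$ such that $\rho(a)$ and $\rho(b)$ have a common fixed point at infinity. This is impossible because $\rho$ is faithful and the stabilizer of a point at infinity is solvable. So the image of $u$ is a bounded distance from $o$, which proves the claim.

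Identify the universal cover of $M$ with $\HH^3$. By Lemma~\ref{blocklem}, the action of $\pi_1(M)$ restricts to a discrete, faithful representation of each $\pi_1(K)$. We can therefore choose a short equivariant map on the vertices of one lift of each block, and carry it to the other lifts by the deck group. If a vertex lies in two lifted blocks then it lies in a lifted page common to both, so the two values are at most $\delta$ apart. Choose one value at each vertex, equivariantly. The endpoints of every edge are now sent to points at most $\lambda + 2\delta$ apart.

Extend this map over the simplices by straightening. The result is equivariant, so it descends to a map $f$ homotopic to the identity. Each lifted tetrahedron has an image of bounded diameter, and $\pi_1(K)$ is generated by edge loops of bounded length based at any given vertex of $K$. The Lemma follows.
\end{proof}

\begin{Lem}
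\label{thicklem}
The injectivity radius of $M$ is at least $c$, and each ball of radius one in $M$ meets $f(K)$ for at most $C$ blocks $K$.
\end{Lem}

\begin{proof}
The map $f$ has degree one, so it is onto. By Lemma~\ref{maplem}, every point of $M$ is thus the base point of two non-commuting loops of bounded length. A closed geodesic has an embedded tubular neighborhood whose radius goes to infinity as the length of the geodesic goes to zero~\cite{bm}, and all loops in this tube commute. So there is a positive lower bound on the lengths of closed geodesics, and hence on the injectivity radius.

Let $x \in \HH^3$ project to the center of a ball of radius one. If $f(K)$ meets the ball then some conjugate of $\pi_1(K)$ is generated by elements that move $x$ at most a fixed distance. By the bound on the injectivity radius, the number of elements of $\pi_1(M)$ that do so is bounded. So the number of subgroups that they can generate is bounded as well. By Lemma~\ref{blocklem}, different blocks give different subgroups.
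\end{proof}

\section{Systoles}
\label{syssect}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We will show that the manifolds $M = M_m$ have the required properties for large $m$. They are hyperbolic, with $H_1(M) \cong H_2(M) \neq 0$ and injectivity radius at least $c$. The last bound implies that $M$ is covered by at most $C \vol(M)$ balls of radius one. There are at least $n$ blocks, so $n \leq C \vol(M)$ by Lemma~\ref{thicklem}. In particular, the volumes go to infinity. By (\ref{voleq}), it remains to show that $\sys_1(M) \geq c \log n$ and $\sys_2(M) \geq cn$.

Let $\sigma$ be a loop of length $\ell$ that is non-zero in $H_1(M)$. By Poincar\'e duality and the fact that the splitting is full, there is a cocycle $w$ on $X$ such that $\sum w(e) P_e$ has odd intersection number with $\sigma$. Let $E$ be the subgraph of $X$ formed by the edges $e$ for which $f(P_e)$ meets $\sigma$. Every page lies in a block and each block contains a bounded number of pages. By Lemma~\ref{thicklem}, $E$ has at most $C(\ell + 1)$ edges.

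Assume for contradiction that every embedded loop in $E$ is homotopically trivial in $X$. Then $w$ restricts to a coboundary on $E$, so without changing its class we can assume that $w$ vanishes on $E$. The image under $f$ of $\sum w(e) P_e$ is then a homologous cycle disjoint from $\sigma$, contradicting the choice of $w$. So $E$ contains a non-trivial embedded loop, and $C(\ell + 1) \geq c \log n$ by Lemma~\ref{conglem}. This gives the bound on $\sys_1(M)$ for large $m$.

Next, let $S$ be a cycle of least area in a non-zero class $\beta \in H_2(M)$. Such a cycle exists and is a smooth, embedded minimal surface~\cite{federer}, which may be one-sided. Within any embedded ball, $S$ is two-sided and stable. Schoen's estimate~\cite{schoen} bounds the second fundamental form $A$ of a two-sided stable minimal surface at the center of such a ball, in terms of the radius. By Lemma~\ref{thicklem}, we thus have $|A| \leq C$ on all of $S$. The Gauss curvature of $S$ is $-1 - |A|^2/2$, so the Gauss-Bonnet Theorem and (\ref{genuseq}) give
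$$cn \leq \|\beta\| \leq \chi_-(S) = \frac{1}{2\pi} \int_S \left(1 + \tfrac{1}{2}|A|^2\right) \leq C \area(S).$$
This gives the bound on $\sys_2(M)$.
\end{proof}

We do not know whether the manifolds in Theorem~\ref{mainthm} can be chosen to be covers of a single manifold, or to have injectivity radius going to infinity.

\section{The upper bound}
\label{uppersect}

\begin{proof}[Proof of Theorem~\ref{upperthm}]
Write $V = \vol(M)$ and $\ell = \sys_1(M)$. Call a point \textit{thin} if it lies on a homotopically non-trivial loop of length less than $\epsilon$, and \textit{thick} otherwise. In the hyperbolic case, let $\epsilon$ be a Margulis constant, so that the thin points form disjoint tubes around closed geodesics. In the second case, let $\epsilon = \iota$, so that there are no thin points.

Let $\rho = \max\{\ell, \epsilon\}/5$ and let $z_1, \dots, z_k$ be a maximal $\rho$-separated set of thick points. The balls of radius $\epsilon/10$ around these points are disjoint and embedded, so $1 \leq k \leq CV$. A ball around $z_j$ of radius at most $2\rho$ is either embedded or has radius less than $\ell/2$. In both cases, every loop in it is trivial in $H_1(M)$.

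We will choose closed balls $B_j$ around the points $z_j$ one at a time. Given $B_1, \dots, B_{j-1}$, let $g_j(t)$ be $V/k$ plus the volume of the part of $B(z_j,t)$ outside the earlier balls. Then $g_j(2\rho)/g_j(\rho) \leq k + 1$. By the coarea formula, there is a radius $t_j \in [\rho, 2\rho]$ such that the part $Z_j$ of $\partial B(z_j,t_j)$ outside the earlier balls satisfies
$$\area(Z_j) \leq \frac{\log(k+1)}{\rho} \, g_j(t_j).$$
Let $B_j = B(z_j,t_j)$. These balls cover the thick points, and $\sum g_j(t_j) \leq 2V$.

In each tube whose core is non-zero in $H_1(M)$, take a totally geodesic meridian disk. If the tube has radius $R$ and core length $\lambda$ then its volume is $\pi \lambda \sinh^2 R$, and the disk has area $2\pi(\cosh R - 1) \leq \pi \sinh^2 R$. Since $\lambda \geq \ell$, these disks have total area at most $V/\ell$. Let $Z$ be the union of the disks and the sets $Z_j$.

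A connected set disjoint from $Z$ lies either in the first ball that it meets or in a tube. Thus every loop in $M \setminus Z$ is trivial in $H_1(M)$. Take a connected double cover of $M$ and choose a lift of each component of $M \setminus Z$. The boundary of the union of these lifts is invariant under the deck transformation. It descends to a mod 2 cycle, contained in $Z$, that is dual to the non-zero class defining the cover. So
$$\sys_2(M) \leq \area(Z) \leq \frac{2V \log(k+1)}{\rho} + \frac{V}{\ell}.$$
Since $\ell \leq 5\rho$, we find $\ell \, \sys_2(M) \leq 10 V \log(k+1) + V$. The Theorem follows because $1 \leq k \leq CV$.
\end{proof}

\section{Prescribing the norm}
\label{normsect}

The last proof applies Theorem~\ref{distthm} to a quotient of a cube by a linear code. Fourier analysis on such quotients was used in a similar way by Khot and Naor~\cite{kn}.

\begin{proof}[Proof of Theorem~\ref{normthm}]
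Let $J = \Z_2^r \setminus \{0\}$. The group $G = \Hom(\Z_2^r, \Z_2)$ acts on the cube $[0,1]^J$, with $g$ reflecting the coordinates $j$ for which $g(j) = 1$. Each non-trivial element reflects $2^{r-1} \geq 4$ coordinates, so the action is free on the 2-skeleton. The quotient $X$ of the 2-skeleton is admissible, $\pi_1(X) = G$ and $H^1(X) = \Z_2^r$.

Each edge of $X$ has a direction $j \in J$, and there is the same number $q$ of edges in every direction. The number of sides mapping to an edge is $|J| - 1$, which is even. Choose $k$ so that each $ky(j)/q$ is an even integer greater than $|J|$. We can then give each edge in direction $j$ a page with $|\chi| = ky(j)/q$.

The edges in direction $\alpha$ form a cocycle that represents $\alpha$, so $\|\alpha\|_X \leq ky(\alpha)$. Conversely, let $w$ be any cocycle representing $\alpha$. Its lift to the cube is the coboundary of a function $\phi : \{0,1\}^J \to \Z_2$ with $\phi(gu) = \phi(u) + g(\alpha)$. Expand
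$$(-1)^{\phi(u)} = \sum_{S \subset J} a_S \, (-1)^{\sum_{j \in S} u_j}.$$
The transformation rule for $\phi$ implies that $a_S = 0$ unless $\sum_{j \in S} j = \alpha$. By Parseval's identity, $\sum a_S^2 = 1$ and the proportion of edges in direction $j$ on which $w$ is non-zero is $\sum_{S \ni j} a_S^2$. Therefore
$$|w| = k \sum_S a_S^2 \sum_{j \in S} y(j) \geq k y(\alpha).$$

By Lemma~\ref{filllem} and Theorem~\ref{distthm}, there is an irreducible, atoroidal manifold $M$ whose $\Z_2$-Thurston norm is $\|\cdot\|_X = ky$. An irreducible Seifert fibered space with no incompressible torus has Heegaard genus at most two, while $H_1(M)$ has dimension $r \geq 3$. So $M$ is hyperbolic by the Geometrization Theorem~\cite{mt}.
\end{proof}

\end{document}
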